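# Boundedness and unboundedness of birationally rigid Fano varieties

Claude

*Autonomous unpublished manuscript*

## §1 Introduction and statement of results

Smooth Fano varieties of a given dimension form a bounded family [KMM92], but singular ones do not. One would therefore like to know which extra hypotheses restore boundedness.

Hypotheses on the singularities are now well understood. McKernan [McK02] considered Fano pairs of fixed Cartier index. Birkar [Bir19], [Bir21] proved that a positive lower bound $\epsilon$ for the log discrepancy suffices. Bie, Du and Yu [BDY26] have determined how fast the degree can grow as $\epsilon$ tends to zero.

McKernan also proposed a hypothesis in which $\epsilon$ does not appear. Conjecture 1.10 of [McK02] predicts that kawamata log terminal (klt) Fano pairs $(X,\Delta)$ of fixed dimension are bounded as soon as $X$ is birationally rigid. He singled out Picard number one as the case of interest. We disprove this conjecture, and we determine exactly the rigid birational classes in which it holds. We work over $\mathbb C$, with varieties of dimension $n\ge 2$.

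**1.1 Definition.** A normal projective variety $X$ is of **Fano type** if there is a klt pair $(X,\Delta)$ with $-(K_X+\Delta)$ ample. It is **Fano** if we may take $\Delta=0$, and its **degree** is then $(-K_X)^n$.

Let $X$ be rationally connected. A **terminal model** of $X$ is a $\mathbb Q$-factorial terminal Fano variety of Picard number one which is birational to $X$. We say that $X$ is **birationally solid** [AO18] if it is not birational to a Mori fibre space with positive dimensional base. It is **birationally rigid** if in addition all its terminal models are isomorphic.

Every smooth hypersurface of degree $n+1$ in $\mathbb P^{n+1}$, $n\ge3$, is birationally rigid [IM71], [dF13].

**1.2 Theorem.** *For every $n\ge3$ there are a smooth hypersurface $V\subset\mathbb P^{n+1}$ of degree $n+1$ and a sequence of Fano varieties $X_k$ such that*

1. *$X_k$ is birational to $V$,*
2. *$X_k$ is $\mathbb Q$-factorial of Picard number one,*
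3. *$X_k$ is K-stable, and*
4. *the degree of $X_k$ tends to zero.*

*The varieties $X_k$ are birationally rigid and do not form a bounded family.*

Definition 1.8 of [McK02] is a substitute for rigidity, which asks that certain covering families of curves be numerically proportional. This is automatic in Picard number one, so (1.2) disproves the conjecture under either definition.

To explain the failure we use a variant of the tigers of Keel and McKernan [KM99].

**1.3 Definition.** An **anticanonical divisor** on a normal projective variety $X$ is an effective $\mathbb Q$-divisor $D$ with $K_X+D\sim_{\mathbb Q}0$. A **tiger of $D$** is a prime divisor on some birational model of $X$ whose log discrepancy with respect to $(X,D)$ is at most zero. A **tiger of $X$** is a tiger of some anticanonical divisor on $X$.

A tiger is a variety of dimension $n-1$, defined up to birational equivalence, so we may ask whether it is uniruled.

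**1.4 Theorem.**

1. *The varieties of Fano type of dimension $n$ with no uniruled tiger form a bounded family.*
2. *If $X$ is of Fano type and has a uniruled tiger, then there are birational morphisms $Y\to X$ with $Y$ of Fano type and of arbitrarily large Picard number.*

Thus the varieties of Fano type lying over $X$ are bounded if and only if $X$ has no uniruled tiger. For solid varieties the dichotomy is already visible in Picard number one, and it is decided on the terminal models.

**1.5 Theorem.** *Let $X$ be birationally solid of dimension $n$. The following are equivalent.*

1. *The varieties of Fano type birational to $X$ form a bounded family.*
2. *The $\mathbb Q$-factorial Fano varieties of Picard number one birational to $X$ form a bounded family.*
3. *No terminal model of $X$ has a uniruled tiger.*

*Moreover the union of the families in (1), taken over all $X$ of dimension $n$ which satisfy (3), is bounded.*

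In view of (1.2.4) one might try to repair the conjecture by bounding the degree from below. Here too there is an exact answer.

**1.6 Theorem.** *Let $X$ be birationally solid. The following are equivalent.*

1. *For every $v>0$, the Fano varieties of degree at least $v$ birational to $X$ form a bounded family.*
2. *The same holds for $\mathbb Q$-factorial Fano varieties of Picard number one.*
3. *Every anticanonical divisor on every terminal model of $X$ is log canonical.*
4. *Every Fano variety birational to $X$ is K-stable.*

**1.7 Corollary.** *For every $n\ge3$ there are a number $v>0$ and an unbounded family of $\mathbb Q$-factorial Fano varieties of Picard number one and degree at least $v$, all birational to the Fermat hypersurface of degree $n+1$ in $\mathbb P^{n+1}$.*

Many unbounded families of Fano varieties were already known. Lin [Lin03] showed that Fano threefolds of Picard number one are not even birationally bounded. Johnson and Kollár [JK01] found infinite series of Fano weighted hypersurfaces. What is new in (1.2) and (1.7) is that the examples lie in a single rigid birational class.

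In the other direction, Pukhlikov [Puk05] proved that every anticanonical divisor on a general hypersurface of degree $n+1$ and dimension $n\ge5$ is canonical. The tigers of such a hypersurface are hyperplane sections with canonical singularities and trivial canonical class, so (1.5.3) holds. Both alternatives of (1.5) therefore occur among smooth hypersurfaces of the same degree and dimension.

Several ingredients come from earlier work.

- Birkar [Bir19] proved that Fano varieties with no tiger at all are bounded. Statement (1.4.1) is a short deduction from his theorems, along the same lines.
- Passing to a Mori fibre space in order to constrain the varieties of Fano type in a birational class goes back to Pukhlikov [Puk05] and Krylov [Kry18].
- Repeated blow ups give unbounded crepant models in [CLZ25, Remark 6.1].
- The construction of §4 is modelled on the geometry of the log canonical places of a nodal plane cubic; see for example [LXZ22, §6].

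The scope of these results is limited. They settle McKernan's conjecture, but they are not comparable in depth with the boundedness theorems above, and their positive halves rely on those theorems.

**Sketch of proof of (1.2).** Take a smooth quartic threefold $V$ with a hyperplane section $E$ which has an ordinary triple point. Then $(V,E)$ is log canonical and $E$ is a rational tiger. We keep the affine variety $V\setminus E$ and change the divisor at infinity.

Blow up the triple point. Then blow up $k$ more times, each time along the intersection of $E$ with the last exceptional divisor. The final divisor $E_k$ is again a tiger, so extracting it alone gives a variety of Fano type.

The order of $E$ along $E_k$ is about $k$. The order along $E_k$ of an anticanonical divisor not containing $E$ is bounded independently of $k$. So the strict transform of $E$ does not move and can be contracted, and the result is $X_k$. A function with a pole of order $d$ along $E$ has a pole of order about $kd$ along $E_k$. Hence the degree of $X_k$ is $O(k^{-3})$.

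The construction needs only a log canonical anticanonical divisor with a tiger which meets a second component of positive coefficient. By adjunction a uniruled tiger always does so, and this leads to the general statements.

## §2 Calculus of anticanonical divisors

For singularities of pairs and the minimal model program (MMP) we follow [KM98]. A birational contraction is a birational map whose inverse contracts no divisor.

Let $D$ be an anticanonical divisor on $X$. Then $D=-\frac1m\operatorname{div}_X\omega$ for some rational $m$-canonical form $\omega$. If $Y$ is any normal projective birational model of $X$, the **trace** of $D$ on $Y$ is
$$D_Y=-\tfrac1m\operatorname{div}_Y\omega .$$
We have $K_Y+D_Y\sim_{\mathbb Q}0$. The log discrepancy of a divisor $E$ with respect to $(Y,D_Y)$ is
$$a(E,D)=1+\tfrac1m\operatorname{ord}_E\omega ,$$
which does not depend on $Y$. So if $D_Y$ is effective, it is an anticanonical divisor with the same tigers as $D$.

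If $X\dashrightarrow Y$ is a birational contraction, then $D_Y$ is the pushforward of $D$ and is effective. If $Y\to X$ is a morphism, then $D_Y$ is the log pullback of $D$.

**2.1 Lemma.** *Let $X$ be of Fano type.*

1. *Let $B$ be a log canonical anticanonical divisor. Let $E_1,\dots,E_r$, $r\ge0$, be exceptional divisors over $X$ with $a(E_i,B)<1$. Then there is a birational morphism $Y\to X$, with $Y$ $\mathbb Q$-factorial of Fano type, whose exceptional divisors are exactly the $E_i$. The trace $B_Y$ is effective.*
2. *If $X$ is $\mathbb Q$-factorial, we may run the $G$-MMP for any $\mathbb Q$-divisor $G$. Every variety which appears is $\mathbb Q$-factorial of Fano type. At the end either $G$ is semiample or there is an extremal contraction of fibre type.*
3. *If $X$ is $\mathbb Q$-factorial of Picard number one, then $X$ is Fano.*

*Proof.* Choose a klt pair $(X,\Delta)$ with $-(K_X+\Delta)$ ample, and put $\Delta_t=(1-t)B+t\Delta$. For small rational $t>0$ the pair $(X,\Delta_t)$ is klt, the divisor $-(K_X+\Delta_t)$ is ample, and each $E_i$ has log discrepancy less than one.

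Extract the $E_i$ using [BCHM10, 1.4.3]. The log pullback $\Gamma$ of $\Delta_t$ is effective and klt, and $-(K_Y+\Gamma)$ is big and nef. Hence $Y$ is of Fano type. The coefficient of $E_i$ in $B_Y$ is $1-a(E_i,B)>0$. This proves (1).

Statement (2) is [BCHM10, 1.3.2] together with [PS09, 2.8]. In (3), $X$ is klt and $-K_X=-(K_X+\Delta)+\Delta$ is ample. ∎

We shall use the following results.

**2.2 Theorem.** *Fix $n\ge 2$ and $\epsilon,v>0$.*

1. [Bir19, Theorem 1.7] *There is an integer $N=N(n)\ge2$ with the following property. If $X$ is of Fano type of dimension $n$ and $-K_X$ is $\mathbb Q$-Cartier and nef, then there is a log canonical anticanonical divisor $B$ with $N(K_X+B)\sim0$.*
2. [Bir21, Theorem 1.1] *The projective varieties $X$ of dimension $n$ which admit an $\epsilon$-log canonical pair $(X,\Delta)$ with $-(K_X+\Delta)$ big and nef form a bounded family.*
3. [Jia20] *The K-semistable Fano varieties of dimension $n$ and degree at least $v$ form a bounded family.*
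4. [Tia87], [OS12] *If every anticanonical divisor on a Fano variety $X$ of dimension $n$ is log canonical, then $X$ is K-stable.*

The Picard number is bounded in a bounded family, since the second Betti number is. In Picard number one we detect unboundedness as follows.

**2.3 Lemma.** *Let $X_k$ be a sequence of $\mathbb Q$-factorial projective varieties of dimension $n$ and Picard number one. If there are prime divisors $E_k\subset X_k$ with $E_k^n\to0$, then the $X_k$ do not form a bounded family.*

*Proof.* Otherwise there are very ample divisors $A_k$ with $A_k^n\le M$ for some fixed $M$. Write $E_k\equiv\delta_kA_k$. Then $\delta_kA_k^n=A_k^{n-1}\cdot E_k\ge1$. So $E_k^n=\delta_k^nA_k^n\ge M^{1-n}$, a contradiction. ∎

## §3 Uniruled tigers

**3.1 Lemma.** *Let $X$ be of Fano type and let $B$ be a log canonical anticanonical divisor. Every tiger of $B$ which is exceptional over $X$ is uniruled.*

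*Proof.* Extract the tiger by (2.1.1), to get $\pi\colon Y\to X$. There is a klt pair $(Y,\Gamma)$ with $-(K_Y+\Gamma)$ ample. By [Kaw91, Theorem 1], every component of the exceptional locus of $\pi$ is then covered by rational curves. ∎

**3.2 Lemma.** *Let $X$ be of Fano type. Suppose that some anticanonical divisor $D$ is not log canonical. Then there is a log canonical anticanonical divisor $B$ with a uniruled tiger $E$. Moreover we may assume that some component of $B$ is an ample Cartier divisor which does not contain the centre of $E$.*

*Proof.* Choose a klt pair $(X,\Delta)$ with $-(K_X+\Delta)$ ample. There is a rational number $0<t<1$ such that $\Theta=(1-t)D+t\Delta$ is log canonical but not klt. Let $E$ be a divisor of log discrepancy zero for $(X,\Theta)$.

The divisor $-(K_X+\Theta)$ is ample. Let $A$ be a general member of $|-m(K_X+\Theta)|$, with $m$ large and divisible. Then $B=\Theta+\frac1mA$ is a log canonical anticanonical divisor, $E$ is a tiger of $B$, and $A$ does not contain the centre of $E$.

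If $E$ is exceptional over $X$, it is uniruled by (3.1). Otherwise let $E^\nu$ be its normalisation. Adjunction gives
$$K_{E^\nu}+\Theta'=(K_X+\Theta)|_{E^\nu},$$
where $\Theta'$ is effective. Thus $K_{E^\nu}$ is negative on a general complete intersection curve, and $E$ is uniruled by [MM86]. ∎

In particular, if a variety of Fano type has a uniruled tiger, then some *log canonical* anticanonical divisor has one.

**3.3 Lemma.** *Let $B$ be a log canonical anticanonical divisor on $X$ with a uniruled tiger $E$. Let $W\to X$ be a log resolution of $(X,B)$ on which $E$ is a divisor. Then $E$ meets another component $S$ of $B_W$ whose coefficient $b$ satisfies $0<b\le1$.*

*Let $C$ be a component of $E\cap S$. For $k\ge1$ let $v_k=\operatorname{ord}_{E_k}$ be the monomial valuation at the generic point of $C$ with weight $k$ along $E$ and weight $1$ along $S$. Then*

1. *the $E_k$ are distinct exceptional divisors over $X$, with $a(E_k,B)=1-b<1$, and*
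2. *if $G$ is an effective $\mathbb Q$-divisor on $W$ whose support does not contain $E$, then $v_k(G)\le\operatorname{mult}_C(G|_E)$ for all $k$.*

*Proof.* By adjunction, $K_E\sim_{\mathbb Q}-(B_W-E)|_E$. Since $E$ is smooth and uniruled, the right hand side is not effective. So some component $S\ne E$ with positive coefficient $b$ meets $E$. We have $b\le1$ because $B$ is log canonical.

The centre of $v_k$ on $W$ is $C$, which has codimension two. Log discrepancy is linear in the weights of a monomial valuation, so
$$a(E_k,B)=k\,a(E,B)+a(S,B)=1-b.$$
This proves (1).

Let $e$ and $s$ be local equations for $E$ and $S$ at the generic point of $C$. Suppose that $h$ is regular there and that $h|_E$ vanishes to finite order $\nu$ along $C$. Then the monomial $s^\nu$ occurs in the expansion of $h$ in $e$ and $s$. Hence $v_k(h)\le\nu$, which proves (2). ∎

*Proof of (1.4).* Suppose that $X$ has a uniruled tiger. By (3.2) we may assume that it is a tiger of a log canonical anticanonical divisor. By (3.3.1) and (2.1.1) we may extract $E_1,\dots,E_r$ for any $r$. The result is $\mathbb Q$-factorial of Fano type, with Picard number greater than $r$. This proves (2).

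Now suppose that $X$ has no uniruled tiger. Let $X'\to X$ be a small $\mathbb Q$-factorialisation and run the $(-K_{X'})$-MMP. Since $-K_{X'}$ is big, this ends with a variety $X''$ of Fano type on which $-K_{X''}$ is semiample. The spaces $H^0(-mK)$, for divisible $m$, are unchanged throughout. Taking traces therefore identifies the anticanonical divisors on $X$ with those on $X''$. In particular $X''$ has no uniruled tiger.

Let $B$ be the divisor on $X''$ given by (2.2.1). Its log discrepancies are non-negative multiples of $1/N$. By (3.1), no exceptional divisor over $X''$ has log discrepancy zero. Hence $X''$ is $\frac1N$-log canonical.

Let $\Gamma$ be $\frac1m$ times a general member of $|-mK_{X''}|$, with $m$ large and divisible. Then $(X'',\Gamma)$ is $\frac1N$-log canonical, and so is $(X,\Gamma_X)$, where $\Gamma_X$ is effective. Choose a klt pair $(X,\Delta)$ with $-(K_X+\Delta)$ ample, and put $\Delta'=\frac12(\Gamma_X+\Delta)$. Then $(X,\Delta')$ is $\frac1{2N}$-log canonical and $-(K_X+\Delta')$ is ample. Statement (1) follows from (2.2.2). ∎

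## §4 Exchanging a tiger for a divisor of small volume

**4.1 Lemma.** *Let $Z$ be a $\mathbb Q$-factorial Fano variety of dimension $n$ and Picard number one. Let $B=E+R$ be a log canonical anticanonical divisor, where $E$ is a uniruled prime divisor on $Z$ and $R\ge0$. Let $b$ and $E_k$ be as in (3.3).*

*There is a constant $c>0$ such that for every $k>c$ there is a $\mathbb Q$-factorial Fano variety $X_k$ of Picard number one, birational to $Z$, with the following properties.*

1. *The prime divisors on $X_k$ are $E_k$ and the prime divisors on $Z$ other than $E$. The trace of $B$ is $bE_k+R_k$, where $R_k$ is the strict transform of $R$.*
2. *If $f\in H^0(X_k,mE_k)$ is not constant, then $\operatorname{div}_Zf=d(G-E)$, where $G$ is an effective $\mathbb Q$-divisor not containing $E$ and $0<d\le m/(k-c)$.*
3. *$E_k^n\le E^n/(k-c)^n$. In particular no infinite set of the $X_k$ is bounded.*
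4. *If $R\ne0$, then the degree of $X_k$ is bounded below by a positive number independent of $k$.*

*Proof.* Let $g\colon W\to Z$ be the log resolution used in (3.3), and let $E_W$ be the strict transform of $E$. Put $e_k=v_k(g^*E)$, so that $e_k\ge k$. From now on we omit pullbacks when we evaluate $v_k$.

Let $G\sim_{\mathbb Q}E$ be effective and not contain $E$. Then $g^*G|_{E_W}$ is an effective divisor in a fixed numerical class. Intersecting with a power of an ample divisor on $E_W$, we see that its multiplicity along $C$ is at most some constant $c>0$. By (3.3.2),
$$v_k(G)\le c\quad\text{for all such }G\text{ and all }k.\tag{4.1.5}$$

Fix $k>c$. By (2.1.1) there is a morphism $\pi\colon Y_k\to Z$ which extracts only $E_k$, where $Y_k$ is $\mathbb Q$-factorial of Fano type and has Picard number two. The strict transform of $E$ is $\tilde E=\pi^*E-e_kE_k$.

We claim that $\tilde E$ has Iitaka dimension zero. Let $D\sim_{\mathbb Q}\tilde E$ be effective. Then $D=\pi^*\pi_*D-e_kE_k$, so $v_k(\pi_*D)\ge e_k$. Suppose that $\pi_*D\ne E$. As $E$ is ample, we may write
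$$\pi_*D=\theta E+(1-\theta)G,$$
where $0\le\theta<1$ and $G$ is as in (4.1.5). Then $v_k(\pi_*D)\le\theta e_k+(1-\theta)c<e_k$, a contradiction. So $D=\tilde E$, which proves the claim.

Run the $\tilde E$-MMP on $Y_k$, and let $X_k$ be the result. Since $\tilde E$ is effective, its transform on $X_k$ is semiample. This transform has Iitaka dimension zero, so it is zero. Thus $\tilde E$ is contracted. No other divisor is contracted, since every curve which is negative against $\tilde E$ lies in $\tilde E$. Hence $X_k$ has Picard number one, and it is Fano by (2.1.3). The coefficient of $E_k$ in the trace of $B$ is $b$, by (3.3.1). This proves (1).

Let $f$ be as in (2). By (1), its only pole on $Z$ is $E$. Let $d>0$ be the order of this pole. Then $\operatorname{div}_Zf=d(G-E)$ with $G$ as in (4.1.5), and
$$-m\le v_k(f)=d\,(v_k(G)-e_k)\le d\,(c-k).$$
This proves (2). It follows that
$$H^0(X_k,mE_k)\subset H^0\bigl(Z,\lfloor m/(k-c)\rfloor E\bigr).$$
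Letting $m$ tend to infinity gives the inequality in (3). The rest of (3) follows from (2.3).

Finally suppose that $R\neq0$. Then $R$ is ample, and it does not contain $E$ because $B$ is log canonical. By (3.3.2), $v_k(R)$ is bounded independently of $k$. Choose a rational number $0<\lambda\le1$ with $\lambda v_k(R)\le b$ for all $k$.

If $f\in H^0(Z,m\lambda R)$, then $v_k(f)\ge-m\lambda v_k(R)\ge-mb$. So $f\in H^0(X_k,m(bE_k+R_k))$. Therefore
$$(-K_{X_k})^n=(bE_k+R_k)^n\ge\lambda^nR^n,$$
which proves (4). ∎

## §5 Birationally solid varieties

Solidity lets us move tigers in two directions: onto a terminal model, and onto a variety of Picard number one on which a given tiger is a divisor.

**5.1 Lemma.** *Let $X$ be a birationally solid variety of Fano type. There is a terminal model $V$ such that the trace on $V$ of every anticanonical divisor on $X$ is effective.*

*Proof.* Passing to a small $\mathbb Q$-factorialisation, we may assume that $X$ is $\mathbb Q$-factorial and so klt. By [BCHM10, 1.4.3] there is a birational morphism $\pi\colon Y\to X$ such that $Y$ is $\mathbb Q$-factorial and terminal, and $K_Y+F=\pi^*K_X$ with $F\ge0$. If $D$ is anticanonical on $X$, then $D_Y=F+\pi^*D$ is effective.

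The $K_Y$-MMP gives a birational contraction $Y\dashrightarrow V$ to a Mori fibre space. By solidity its base is a point, so $V$ is a terminal model. The trace $D_V$ is the pushforward of $D_Y$ and is effective. ∎

**5.2 Lemma.** *Let $X$ be a birationally solid variety of Fano type. Let $B$ be a log canonical anticanonical divisor with a tiger $E$. Then there is a $\mathbb Q$-factorial Fano variety $Z$ of Picard number one, birational to $X$, on which $E$ is a divisor and $B_Z=E+R$ with $R\ge0$.*

*If some component $A$ of $B$ is an ample Cartier divisor which does not contain the centre of $E$, then $R\ne0$.*

*Proof.* By (2.1.1) there is a $\mathbb Q$-factorial variety $Y$ of Fano type over $X$ on which $E$ is a divisor and $B_Y$ is effective. Run the $(-E)$-MMP.

Every extremal ray which is contracted is positive against $E$, so $E$ itself is never contracted. In particular $-E$ never becomes semiample. The program therefore ends with an extremal contraction of fibre type $Z\to T$.

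The general fibre is of Fano type, so it is uniruled. If $T$ had positive dimension, then running the MMP over $T$ on a resolution of $Z$ would give a Mori fibre space with positive dimensional base. Hence $T$ is a point, and $Z$ is Fano of Picard number one. The trace $B_Z$ is the pushforward of $B_Y$, so it is effective and contains $E$ with coefficient one.

The strict transform of $A$ on $Y$ is the pullback of $A$, which is big. Its pushforward to $Z$ is big as well. It is therefore non-zero, and it is a component of $R$. ∎

*Proof of (1.5).* Clearly (1) implies (2).

Suppose that (3) fails. By (3.2), some terminal model carries a log canonical anticanonical divisor with a uniruled tiger. Apply (5.2) and then (4.1). By (4.1.3), statement (2) fails.

Suppose that (3) holds, and let $X'$ be of Fano type and birational to $X$. By (5.1), every tiger of $X'$ is a tiger of a terminal model. So $X'$ has no uniruled tiger. Thus $X'$ belongs to the bounded family of (1.4.1), which depends only on $n$. This proves (1) and the last assertion. ∎

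*Proof of (1.6).* If (3) holds then, by (5.1), every anticanonical divisor on a Fano variety birational to $X$ is log canonical. So (3) implies (4), by (2.2.4). Statement (4) implies (1) by (2.2.3), and (1) clearly implies (2).

Suppose that (3) fails on a terminal model. Take $B$ and $E$ as in (3.2). By (5.2) we obtain $Z$ with $B_Z=E+R$ and $R\ne0$. By (4.1.3) and (4.1.4), statement (2) fails. ∎

## §6 Hypersurfaces of index one

To prove K-stability we need a uniform form of inversion of adjunction.

**6.1 Lemma.** *Let $Y$ be a smooth projective variety, let $C\subset Y$ be a smooth prime divisor, and let $\mathcal K$ be a bounded subset of $N^1(Y)_{\mathbb R}$. There is a number $\eta_0>0$ with the following property. If $G$ is an effective $\mathbb Q$-divisor with class in $\mathcal K$ which does not contain $C$, then $(Y,C+\eta G)$ is log canonical for all $0\le\eta\le\eta_0$.*

*Proof.* The multiplicity of an effective divisor at a point is at most its degree with respect to a very ample divisor. So the multiplicities of $G$ and of $G|_C$ are bounded in terms of $\mathcal K$. Choose $\eta_0$ so that $\eta_0G$ and $\eta_0G|_C$ have multiplicity at most one everywhere.

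Then $(Y,\eta G)$ and $(C,\eta G|_C)$ are log canonical. The first gives the result away from $C$. The second gives it near $C$, by inversion of adjunction [Kaw07]. ∎

*Proof of (1.2).* Take coordinates $x_0,x_1,\dots,x_n,y$ on $\mathbb P^{n+1}$. Let $f_n$ and $f_{n+1}$ be general forms of degrees $n$ and $n+1$ in $x_1,\dots,x_n$. Let $h$ be a general form of degree $n$ in all the variables. Put
$$V=\{x_0f_n+f_{n+1}+yh=0\},\qquad E=V\cap\{y=0\},\qquad p=(1:0:\dots:0).$$

At a singular point of $E$ other than $p$ we would have $f_n=f_{n+1}=0$ and $x_0\,df_n+df_{n+1}=0$. This is impossible, because $\{f_n=f_{n+1}=0\}\subset\mathbb P^{n-1}$ is a smooth complete intersection. So $V$ is smooth along $E\setminus\{p\}$. It is smooth at $p$ since $h(p)\ne0$, and it is smooth off $E$ by Bertini's theorem.

The divisor $E$ has an ordinary $n$-fold point at $p$, with tangent cone $f_n=0$. Projection from $p$ shows that $E$ is rational.

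Let $g\colon W\to V$ be the blow up of $p$, with exceptional divisor $S\cong\mathbb P^{n-1}$. Let $E_W$ be the strict transform of $E$. Then $E_W+S$ has simple normal crossings, and $C=E_W\cap S$ is the smooth hypersurface $f_n=0$ in $S$. Moreover
$$K_W+E_W+S=g^*(K_V+E).$$
So $E$ is a log canonical anticanonical divisor, and (4.1) applies with $Z=V$, $R=0$ and $b=1$.

We obtain $\mathbb Q$-factorial Fano varieties $X_k$ of Picard number one, birational to $V$, with $-K_{X_k}\sim_{\mathbb Q}E_k$. By (4.1.3) their degrees tend to zero and no infinite set of them is bounded. By (2.2.4), it remains to show that for large $k$ every anticanonical divisor $D$ on $X_k$ is log canonical. We may then discard the finitely many other values of $k$.

The divisor $E_k$ is the trace of $E$, so it is log canonical. Any other $D$ is a convex combination of $E_k$ and an anticanonical divisor not containing $E_k$. We may therefore assume that $D$ does not contain $E_k$.

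Write $D=E_k+\frac1m\operatorname{div}f$, where $f\in H^0(X_k,mE_k)$ is not constant. By (4.1.2), the trace of $D$ on $V$ is
$$D_V=E+\tfrac1m\operatorname{div}_Vf=(1-\eta)E+\eta G,\qquad 0<\eta\le\frac1{k-c},$$
where $G\sim_{\mathbb Q}E$ is effective and does not contain $E$. It suffices to find $\eta_0>0$, independent of $G$, such that $D_V$ is log canonical whenever $\eta\le\eta_0$.

Let $H$ be the pullback to $W$ of the hyperplane class. Write
$$g^*G=G_W+\mu S,\qquad G_W|_{E_W}=G'+\nu C,$$
where $G_W$ does not contain $S$ and $G'$ does not contain $C$. The divisor $H-S$ is nef, and
$$H\cdot(H-S)^{n-2}\cdot E_W=n+1,\qquad (H-S)^{n-2}\cdot C=n.$$
Since $G'+(\mu+\nu)C\equiv H|_{E_W}$, it follows that
$$0\le\mu\le\mu+\nu\le\frac{n+1}n<n.$$
In particular the classes of $G_W$ and $G'$ lie in bounded sets which do not depend on $G$. By (6.1) there is a number $0<\eta_0\le1/n$ such that
$$(W,\,S+\eta G_W)\quad\text{and}\quad(E_W,\,C+\eta G')\tag{6.1.1}$$
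are log canonical for all $\eta\le\eta_0$.

The log pullback of $D_V$ is
$$D_W=(1-\eta)E_W+\sigma S+\eta G_W,\qquad\sigma=1-\eta(n-\mu)\in[0,1].$$
By the first pair in (6.1.1), $D_W$ is log canonical away from $E_W$. On $E_W$ we have
$$(\sigma S+\eta G_W)|_{E_W}=\bigl(1-\eta(n-\mu-\nu)\bigr)C+\eta G'\le C+\eta G'.$$
By the second pair in (6.1.1) and inversion of adjunction, $(W,E_W+\sigma S+\eta G_W)$ is log canonical near $E_W$. Hence so is $(W,D_W)$.

Thus every anticanonical divisor on $X_k$ is log canonical once $k\ge c+1/\eta_0$. ∎

*Proof of (1.7).* The Fermat hypersurface is birationally rigid and is its own terminal model. If $\zeta^{n+1}=-1$, then the hyperplane section $x_0=\zeta x_1$ is a cone, with multiplicity $n+1$ at its vertex. The blow up of the vertex has log discrepancy $-1$ with respect to this anticanonical divisor. So (1.6.3) fails, and hence so does (1.6.2). ∎
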